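\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\ff}{\mathfrak f}
\newcommand{\ee}{\mathbf e}
\newcommand{\vv}{\mathbf v}
\newcommand{\Hh}{H_{\rm h}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\CAR}{CAR}

\begin{document}

\title[The Hawking effect and the trans-Planckian problem]{The Hawking effect for fermions on Kerr--Newman spacetime and the trans-Planckian problem}
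\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Dirac fields of any mass and charge on a subextremal Kerr--Newman black hole whose deep interior is replaced by a smooth expanding end, and we change their dispersion relation at a large momentum scale $\Lambda$. The change may be subluminal, superluminal, non-monotonic or anisotropic, provided that it keeps a gap between particles and antiparticles. We prove that every state which is initially unexcited at large momenta and at spatial infinity converges to the Unruh state of the relativistic theory as $t,\Lambda\to\infty$ with $t\le\Lambda^d$, for any $d$. The Hawking effect therefore persists far beyond the logarithmic time at which its usual derivation reaches the cutoff, and beyond the evaporation time. We also show that interactions of trans-Planckian quanta which annihilate their vacuum have no effect on polynomial time scales. The proofs rest on uniform red-shift estimates, adiabatic projections of all orders and a completeness theorem on horizon-penetrating slices.
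\end{abstract}

\maketitle

\section{Introduction and summary}

\subsection{Introduction}
A black hole formed by collapse is expected to leave quantum fields in the Unruh state \cite{U1}, which is empty at past infinity and carries Hawking's thermal radiation \cite{Haw} out of the horizon. For massless fermions on Kerr spacetime, G\'erard, H\"afner and Wrochna \cite{GHW} constructed this state and proved its Hadamard property for slow rotation. H\"afner and Klein \cite{HK1} removed the restriction on the rotation. The emergence of the radiation at late times has been derived in several models of collapse \cite{FH,Ba,Ha}.

These derivations have one step in common. A quantum observed at time $t$ is propagated backwards and approaches the horizon with a momentum of order $\kappa\e^{\kappa t}$, where $\kappa$ is the surface gravity. One then uses that the initial state looks like the vacuum at this momentum. If the relativistic equation is trusted only up to a momentum $\Lambda$, the argument stops at
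\[
t\approx\kappa^{-1}\log(\Lambda/\kappa).
\]
For a solar mass and the Planck scale this is a few milliseconds, whereas evaporation is predicted to take a time of order $\kappa^{-1}(\Lambda/\kappa)^2$. Whether the radiation goes on during that time, regardless of the physics at the scale $\Lambda$, is the \emph{trans-Planckian problem} \cite{J1,He,J3}.

Unruh \cite{U2} proposed to test this by changing the dispersion relation in a preferred frame. Numerical and asymptotic studies of two-dimensional mode equations indicate that the Hawking spectrum survives \cite{U2,BMPS,CJ1,US,CPF}. Other models show deviations after the logarithmic time \cite{ACH,KMYY}. We know of no theorem that controls the modified evolution beyond that time. We prove one here, for rotating and charged black holes in four dimensions and for a large class of dispersion relations.

\subsection{Main result}
Consider a Kerr--Newman black hole with $a^2+Q^2<M^2$, and a stationary time function $t$ which is regular across the event horizon $r=r_+$. A superluminal theory can see behind the horizon, so the interior must be specified. We keep the metric for $r\ge r_1$, where $r_1$ is any radius between the two horizons, and continue it by a smooth expanding end without further horizons (Subsect.~\ref{ss:slices}). The slices are then copies of a complete manifold $X$. The Dirac equation with mass $m\ge0$ and charge $q$ reads $\partial_t\psi=\ii H\psi$ on $L^2(X)$.

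At high frequency its dispersion relation is $\tau=\beta\cdot\xi\pm|\xi|$, where $\beta$ is the shift of the foliation. The modified Hamiltonian $H_\Lambda$ is obtained by replacing this with
\begin{equation}\label{eq:disp}
\tau=\beta\cdot\xi\pm G(x,\xi/\Lambda)\,|\xi|.
\end{equation}
Here $G$ is a positive elliptic symbol of order $p\ge-1$ with $G(x,0)=1$ (Definition \ref{def:G}). Examples are Unruh's law, in which $|\xi|$ is replaced by $\Lambda\tanh(|\xi|/\Lambda)$, and the Bogoliubov law $|\xi|(1+|\xi|^2/\Lambda^2)^{1/2}$. We assume no monotonicity, isotropy or axisymmetry of $G$. Let $\tau^\Lambda_t$ be the dynamics that $H_\Lambda$ induces on the algebra $\CAR(L^2(X))$.

The Unruh state $\omega_{\rm U}$ of the \emph{relativistic} theory is constructed in Section \ref{sec:scatt}. It is pure, and in the exterior its occupation numbers are given by
\begin{equation}\label{eq:thermal}
\frac{1}{1+\e^{2\pi(H+\Omega J-q\Phi)/\kappa}}\;WW^*+\one_{\R^-}(H)\,(1-WW^*).
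\end{equation}
The projection $WW^*$ selects the solutions that come from the horizon. The operator $J$ generates rotations, and $\Omega,\Phi$ are the angular velocity and the electric potential of the horizon.

\begin{theorem}\label{thm:main}
Let $G$ be a dispersion law. Let $\omega_\Lambda$ be states on $\CAR(L^2(X))$, not necessarily quasi-free, which are unexcited at large momenta in the sense of Definition \ref{def:states}. Fix $d>0$ and let
\begin{equation}\label{eq:regime}
t\to\infty,\qquad\Lambda\to\infty,\qquad t\le\Lambda^d.
\end{equation}
\begin{enumerate}
\item For every $\cO\in\CAR(\Ran W)$ one has $\omega_\Lambda(\tau_t^\Lambda(\cO))\to\omega_{\rm U}(\cO)$.
\item If the states $\omega_\Lambda$ are also unexcited at spatial infinity, the same holds for every $\cO\in\CAR(L^2(X))$.
\end{enumerate}
\end{theorem}

The conditions on $\omega_\Lambda$ concern only the two-point function at time $0$. The ground state of the energy measured by the observers normal to the slices satisfies both (Example \ref{ex:ground}).

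Our second result allows nonlinear physics at the cutoff, in the relativistic background evolution. A precise version is Theorem \ref{thm:int}.

\begin{theorem}\label{thm:intro2}
Start the relativistic theory in an adiabatic vacuum of order $N$.
\begin{enumerate}
\item At time $t$, the occupation number of any mode with momenta $\ge\Lambda$ is at most $C_N\,t\,\Lambda^{-2N}$.
\item Add a time-dependent interaction of total strength $\le\Lambda^k$, each term of which ends with the annihilation operator of such a mode or of a reservoir mode. Then the state at time $t$ changes by at most $C_N\,t^{3/2}\Lambda^{k-N}$ in norm.
\end{enumerate}
\end{theorem}

The idea of the proof is to reverse the direction of time in the usual argument. Following a late-time quantum backwards through the region $|\xi|\gtrsim\Lambda$ would require global knowledge of the modified Hamiltonian flow. Instead we prove that the \emph{forward} relativistic evolution is bounded on every Sobolev space, uniformly in time. This is a consequence of the red-shift and of the conservation of $H$. It implies that smooth waves never reach the cutoff. By duality, a wave that has been blue-shifted to large momenta in the backward evolution cannot come back to small momenta, whatever happens to it at the scale $\Lambda$.

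At large momenta, particles and antiparticles decouple to all orders because \eqref{eq:disp} has a gap. The backward solution therefore reaches the initial slice with a definite sign of the frequency, and there it meets the vacuum. The part of the solution that does not go to the horizon escapes to spatial infinity with bounded momentum, and is handled by a propagation estimate which is uniform in $\Lambda$.

\subsection{Physical interpretation and scope}
By \eqref{eq:thermal}, the modified theory radiates at the Hawking temperature $\kappa/2\pi$, with the chemical potentials and transmission coefficients of the relativistic theory. The range \eqref{eq:regime} with $d=3$ already contains the evaporation time. For $p=-1$ the frequency $G|\xi|$ is bounded by $C\Lambda$, so the effect occurs in a theory that has no trans-Planckian frequencies in the preferred frame.

The limits of the result are as follows. The background is fixed, and the collapse enters only through the state on a slice after the horizon has formed, as in \cite{FH}. The convergence concerns smeared correlation functions; we prove nothing about the renormalized stress-energy tensor. We do not treat $t\to\infty$ at fixed $\Lambda$. Modes of arbitrarily large momentum remain in the Hilbert space, so lattice models are excluded, and the question of where the outgoing modes come from in a theory with finitely many degrees of freedom per volume \cite{J3} is not addressed. Finally, some hypothesis on the interior is to be expected: with an inner horizon, superluminal modes bounce and alter the radiation \cite{CJ2}, and the deviations found in \cite{ACH} depend on the physics at the singularity.

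\subsection{Bibliographical remarks and related settings}
The view that Hawking radiation needs only an adiabatic vacuum at intermediate momenta is due to Jacobson \cite{J2}, Polchinski \cite{Po} and Unruh--Sch\"utzhold \cite{US}. These works argue heuristically or by WKB methods; see \cite{DLS} for a recent contribution. The splitting of a late-time test function into a horizon part and a far part goes back to Fredenhagen--Haag \cite{FH}. Gralla--Mizuno--Salamat \cite{GMS} recently used it to argue, at a physical level of rigor, that a relativistic scalar field on Schwarzschild spacetime relaxes to the Unruh state. The Unruh state for bosonic Teukolsky fields on Kerr spacetime is constructed in \cite{HK2}.

Our tools adapt known ideas. The red-shift estimate is a global version of those of Dafermos--Rodnianski \cite{DR} and Vasy \cite{Va}. The adiabatic projections follow Nenciu \cite{Ne}; for the relativistic Dirac equation see \cite{GS}. The far region is treated by the method of Enss \cite{En}. Asymptotic completeness outside the horizon is due to H\"afner--Nicolas \cite{HN} for massless fields and to Daud\'e \cite{Da} for massive charged ones. We need it on slices that cross the horizon, and we derive that version directly from the red-shift estimate.

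\subsection{Structure of the paper}
Sections \ref{sec:geo} and \ref{sec:mod} introduce the geometry, the modified dynamics and the initial states. Sections \ref{sec:red}--\ref{sec:far} contain the three estimates that are uniform in $\Lambda$. Section \ref{sec:scatt} develops the relativistic scattering theory and defines $\omega_{\rm U}$. The main results are proved in Section \ref{sec:proofs}.

\section{The Dirac equation on Kerr--Newman spacetime}\label{sec:geo}

\subsection{The metric}
Let $a^2+Q^2<M^2$. Set $\Delta=r^2-2Mr+a^2+Q^2$, with roots $r_-<r_+$, and $\rho^2=r^2+a^2\cos^2\theta$. In ingoing coordinates $(v,r,\theta,\varphi)$ the inverse metric and the potential are
\begin{equation}\label{eq:metric}
\begin{aligned}
\rho^2g^{-1}&=\Delta\partial_r^2+2\big((r^2+a^2)\partial_v+a\partial_\varphi\big)\partial_r+\partial_\theta^2+\Big(a\sin\theta\,\partial_v+\frac{\partial_\varphi}{\sin\theta}\Big)^2,\\
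A&=-Qr\rho^{-2}(dv-a\sin^2\theta\,d\varphi).
\end{aligned}
\end{equation}
The null vector $-\partial_r$ is future directed. We put
\[
\kappa=\frac{r_+-r_-}{2(r_+^2+a^2)},\qquad\Omega=\frac a{r_+^2+a^2},\qquad\Phi=-\frac{Qr_+}{r_+^2+a^2}.
\]
The field $\partial_v+\Omega\partial_\varphi$ generates the horizon, and $A(\partial_v+\Omega\partial_\varphi)=\Phi$ there.

\subsection{The slices and the interior}\label{ss:slices}
Let $t=v-h(r)$ with $h$ smooth and $h(r_+)=0$. We assume that $h'-1$ is a symbol of order $-\delta$ as $r\to\infty$, for some $0<\delta\le1$, and that $dt$ is time-like, that is,
\begin{equation}\label{eq:h}
\Delta h'^2-2(r^2+a^2)h'+a^2<0.
\end{equation}
The Kerr--Schild time ($h'=1$) and the proper time of observers falling freely from rest at infinity ($\delta=\frac12$) are examples.

Fix $r_1\in(r_-,r_+)$ and let $X=\R_r\times\mathbb S^2$. On $\R_t\times X$ we take any smooth pair $(g,A)$, invariant under $\partial_t$ and $\partial_\varphi$, with the following properties:
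\begin{enumerate}
\item it is given by \eqref{eq:metric} for $r\ge r_1$;
\item $dt$ is time-like everywhere, and $dr$ is time-like for $r<r_+$;
\item for $r\ll0$ one has $A=0$ and, for some $b>1$,
\begin{equation}\label{eq:end}
g=-dt^2+(dr+b\,dt)^2+\e^{-2r}g_{\mathbb S^2}.
\end{equation}
\end{enumerate}
Such pairs exist. Write $g=-\mathsf n^2dt^2+\gamma_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt)$. The condition on $dr$ reads $\beta^r>\mathsf n|dr|_\gamma$. Below $r_1$ one first adds a large multiple of $\partial_r$ to $\beta$, and then interpolates $\mathsf n,\gamma,\beta,A$ to their values in \eqref{eq:end}.

\subsection{The Hamiltonian}
We use the spinor conventions of \cite{GHW}, with the connection $\nabla-\ii qA$ and a mass term. Restricting spinors to the slices, the Dirac equation becomes
\[
\partial_t\psi=\ii H\psi\quad\text{on }L^2=L^2(X;E),
\]
where $E$ is a Hermitian bundle and the norm is the flux of the conserved Dirac current. The operator $H$ is a symmetric first order differential operator. It commutes with the generator $J$ of the rotations in $\varphi$. Its principal symbol is
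\[
\sigma(x,\xi)=\beta\cdot\xi+k(x,\xi),\qquad k=k^*,\quad k^2=|\xi|^2,\quad|\xi|:=\mathsf n|\xi|_\gamma,
\]
with $k$ linear in $\xi$. The eigenvalues and eigenprojections of $\sigma$ are
\[
\lambda_\pm=\beta\cdot\xi\pm|\xi|,\qquad\pi_\pm=\tfrac12(1\pm k/|\xi|).
\]
The covectors $\lambda_\pm dt+\xi$ are null, and $\lambda_+dt+\xi$ is positive on future directed time-like vectors. The backward evolution $\e^{-\ii sH}$, $s\ge0$, follows the Hamilton flows of $\lambda_\pm$.

For large $r$ we use the Cartesian coordinates $z\in\R^3$ associated with $(r,\theta,\varphi)$. There $H-H_0$ has coefficients which are symbols of order $-\delta$ in $z$, where $H_0=\alpha\cdot D+m\alpha_0$ is the flat Dirac operator. We write $\pi^0_\pm(\xi)$ for the eigenprojections of $\alpha\cdot\xi+m\alpha_0$, and $\vv_\pm(\xi)=\pm\xi(\xi^2+m^2)^{-1/2}$. Then $\pi^0_\pm\alpha\pi^0_\pm=\vv_\pm\pi^0_\pm$.

\subsection{Pseudo-differential calculus}
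The manifold $(X,\gamma)$ has bounded geometry, and the coefficients of $H$ are bounded with all their derivatives. We use the uniform calculus of \cite{Sh,GOW}, with weights as in \cite[Sects.~18.4--18.5]{Ho}. Let $\mathsf m$ be a product of powers of $\br\xi$ and $\br{\xi/\Lambda}$, where $\Lambda\ge1$. Then $S(\mathsf m)$ consists of the families of symbols with
\[
|\partial_x^\mu\partial_\xi^\nu s|\le C_{\mu\nu}\,\mathsf m\,\br\xi^{-|\nu|}
\]
in a bounded atlas, with constants independent of the chart and of $\Lambda$. We write $\Psi(\mathsf m)$ for the corresponding operators, up to uniformly smoothing ones, and $\Psi^j=\Psi(\br\xi^j)$. Under composition weights multiply, and symbols multiply up to an error of relative size $\br\xi^{-1}$. We use the G\aa rding inequality for systems, and its sharp form \cite[Thm.~18.6.14]{Ho}.

We fix a quantization $\Op$ by patching Weyl quantizations, with a single Cartesian chart for large $r$. It maps Hermitian symbols to symmetric operators. Let $\br D\ge1$ be a self-adjoint operator in $\Psi^1$ with scalar principal symbol $|\xi|$. The Sobolev space $\cH^N$ has the norm $\|u\|_N=\|\br D^Nu\|$. We set $\Pi_+=\Op(\pi_+)$, with the symbol cut off near $\xi=0$, and $\Pi_-=1-\Pi_+$.

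A symmetric operator in $\Psi^1$, such as $H$, is essentially self-adjoint on $\cH^\infty$. Its unitary group has norm $O(\e^{C|t|})$ on $\cH^N$, as one sees by commuting with $\br D^N$.

\begin{lemma}\label{lem:interior}
For every $u\in L^2$,
\begin{equation}\label{eq:tight}
\lim_{c\to\infty}\limsup_{s\to\infty}\big\|\one_{\{r<r_+-c\e^{-\kappa s}\}}\e^{-\ii sH}u\big\|=0.
\end{equation}
Moreover, $H$ has no eigenvalues.
\end{lemma}
\begin{proof}
Along a past directed causal curve parametrized by $s=-t$ one has $\dot r\ge\lambda_-(dr)$. This quantity has a positive lower bound on $\{r\le r_+-\epsilon\}$ for each $\epsilon>0$. By \eqref{eq:metric},
\begin{equation}\label{eq:speed}
\lambda_-(dr)=\kappa(r_+-r)+O\big((r-r_+)^2\big).
\end{equation}
Hence, if $u$ has compact support, $\e^{-\ii sH}u$ is supported in $\{r\ge r_+-C\e^{-\kappa s}\}$. This gives \eqref{eq:tight} by density.

By \eqref{eq:tight}, an eigenvector vanishes for $r<r_+$. Its current is stationary and conserved, so it has zero flux through every cylinder $\{r=\mathrm{const}\}$. It therefore gives a time-periodic solution in the exterior with the same finite norm on a Boyer--Lindquist slice. Outside a subextremal Kerr--Newman horizon every such solution vanishes \cite{FKSY,WY}.
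\end{proof}

\section{Modified dynamics and initial states}\label{sec:mod}

\subsection{Dispersion laws}
\begin{definition}\label{def:G}
A \emph{dispersion law} of order $p\ge-1$ is a real function $G\in C^\infty(T^*X)$ such that:
\begin{enumerate}
\item $G(x,0)=1$;
\item $G\in S(\br\xi^p)$ and $G\ge c\br\xi^p$ for some $c>0$;
\item for large $|z|$ and $\mu\ne0$, $|\partial_z^\mu\partial_\xi^\nu G|\le C_{\mu\nu}|z|^{-\delta-|\mu|}\br\xi^{p-|\nu|}$.
\end{enumerate}
We set $G_\Lambda(x,\xi)=G(x,\xi/\Lambda)$, $p_+=\max(p,0)$ and
\[
H_\Lambda=H+L_\Lambda,\qquad L_\Lambda=\Op\big((G_\Lambda-1)k\big).
\]
\end{definition}

The isotropic laws are $G=F(|\xi|_\gamma)/|\xi|_\gamma$. Here $F$ is any odd elliptic symbol on $\R$ of order $\ge0$, positive on $(0,\infty)$, with $F'(0)=1$.

The operator $H_\Lambda$ is essentially self-adjoint on $\cH^\infty$, and its unitary group preserves $\cH^\infty$. Indeed, it belongs to $\Psi^1$ if $p\le0$, and it is uniformly elliptic if $p>0$.

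By (1) and (2) of the definition, $L_\Lambda$ is bounded in $\Psi^{1+p_+}$ and $L_\Lambda\in\Lambda^{-1}\Psi^{2+p_+}$. Cutting its symbol smoothly at $|\xi|\sim\Lambda^{1/2}$ gives symmetric operators $L',L''$ with
\begin{equation}\label{eq:split}
L_\Lambda=L'+L'',\qquad L'\in\Lambda^{-1/2}\Psi^1,\qquad L''\in\Lambda^{-j/2}\Psi^{1+p_++j}\quad\text{for all }j\ge0.
\end{equation}

\begin{lemma}\label{lem:short}
There is $c_0>0$ such that for every $u\in L^2$,
\[
\sup_{0\le s\le c_0\log\Lambda}\|(\e^{-\ii sH_\Lambda}-\e^{-\ii sH})u\|\to0\quad\text{as }\Lambda\to\infty.
\]
\end{lemma}
\begin{proof}
For $u\in\cH^\infty$, Duhamel's formula bounds the norm by $C\Lambda^{-1}\e^{C_0s}\|u\|_{2+p_+}$, with $C_0$ independent of $u$. Take $c_0=1/(2C_0)$ and use density.
\end{proof}

\subsection{States}
The $C^*$-algebra $\CAR(L^2)$ is generated by elements $\psi(u)$, antilinear in $u$, with $[\psi(u),\psi(u')]_+=0$ and $[\psi(u),\psi^*(u')]_+=\br{u,u'}$. Any state $\omega$ has \emph{covariances} $c^\pm\ge0$, with $c^++c^-=1$, defined by
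\[
\omega(\psi(u)\psi^*(u'))=\br{u,c^+u'},\qquad\omega(\psi^*(u')\psi(u))=\br{u,c^-u'}.
\]
The modified dynamics is $\tau^\Lambda_t(\psi(u))=\psi(\e^{-\ii tH_\Lambda}u)$.

Fix a smooth nondecreasing function $\chi$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_R(z)=\chi(|z|/R)$.

\begin{definition}\label{def:states}
Let $\omega_\Lambda$ be states with covariances $c_\Lambda^\pm$. They are \emph{unexcited at large momenta} if
\begin{equation}\label{eq:S1}
\big\|(c_\Lambda^\mp)^{1/2}\,\Pi_\pm\,\one_{[R,\infty)}(\br D)\big\|\to0\quad\text{as }R,\Lambda\to\infty.
\end{equation}
They are \emph{unexcited at spatial infinity} if for every $\zeta\in C_c^\infty(\R^3\setminus0)$,
\begin{equation}\label{eq:S2}
\big\|(c_\Lambda^\mp)^{1/2}\,\chi_R\,\zeta(D)\pi^0_\pm(D)\big\|\to0\quad\text{as }R,\Lambda\to\infty.
\end{equation}
\end{definition}

No rate of convergence is required. Condition \eqref{eq:S1} is a uniform version of the leading order of the Hadamard condition.

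\begin{example}\label{ex:ground}
Let $K=H-\Op(\beta\cdot\xi)$, an elliptic self-adjoint operator with principal symbol $k$. Its ground state $c^+=\one_{[0,\infty)}(K)$ satisfies both conditions. Indeed, let $Y=c^\mp\Pi_\pm$. Since $K\Pi_\pm\mp\Pi_\pm\br D$ is bounded, so is $B=|K|Y+Y\br D$. Thus $Y=\int_0^\infty\e^{-\tau|K|}B\e^{-\tau\br D}d\tau$, and the norm in \eqref{eq:S1} is $O(1/R)$. Condition \eqref{eq:S2} holds because $\|\phi(K)\chi_R-\chi_R\phi(H_0)\|\to0$ for $\phi\in C_c^\infty(\R)$, by the resolvent identity and the Stone--Weierstrass theorem.
\end{example}

\section{Red-shift estimates}\label{sec:red}

\subsection{An escape function at zero energy}
We write $\{\lambda,w\}=\partial_\xi\lambda\cdot\partial_xw-\partial_x\lambda\cdot\partial_\xi w$.

\begin{lemma}\label{lem:escape}
There are $c,\epsilon>0$ and an even function $w\asymp|\xi|$, homogeneous of degree one and with uniform symbol bounds, such that
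\[
\{\lambda_\pm,w\}\ge c\,w\quad\text{where }|\lambda_\pm|\le\epsilon|\xi|.
\]
\end{lemma}
\begin{proof}
Since $\lambda_-(x,\xi)=-\lambda_+(x,-\xi)$, it suffices to treat $\lambda_+$. Let $\mathcal C=\{\lambda_+=0,\ \xi\ne0\}$. For large $r$ one has $|\lambda_\pm|\ge|\xi|/2$, so $r$ is bounded above on $\mathcal C$. Fix $r_2$ with $\max(r_1,M)<r_2<r_+$.

\emph{The region $r\ge r_2$.} By \eqref{eq:metric},
\[
-\rho^2\mathsf n^{-2}\lambda_+\lambda_-=\rho^2g^{-1}(\xi,\xi)=\Delta\xi_r^2+2a\xi_r\xi_\varphi+\xi_\theta^2+\frac{\xi_\varphi^2}{\sin^2\theta}=:\mathcal G.
\]
On $\mathcal C$ we have $\xi_r\ne0$, since otherwise $\mathcal G=0$ forces $\xi=0$. The null covector $\xi$ is nonnegative on the future directed vector $-\partial_r$, so $\xi_r<0$. As $\lambda_-<0$ on $\mathcal C$, the Hamilton field of $\lambda_+$ is a positive multiple of that of $\mathcal G$ there. Now $\{\mathcal G,-\xi_r\}=\Delta'\xi_r^2>0$ for $r>M$. Hence $\{\lambda_+,|\xi_r|\}>0$ on $\mathcal C\cap\{r\ge r_2\}$.

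\emph{The end \eqref{eq:end}.} Here $\lambda_+=b\xi_r+|\xi|$ and
\[
\{\lambda_+,|\xi|\}=b\,(|\xi|^2-\xi_r^2)/|\xi|.
\]
This equals $(b-b^{-1})|\xi|$ on $\mathcal C$, and it stays above half that value when $|\lambda_+|/|\xi|$ is small.

\emph{Gluing.} Choose an even elliptic $w_0$, equal to $|\xi_r|$ near $\mathcal C\cap\{r\ge r_2\}$ and to $|\xi|$ for $|r|$ large. For $r<r_+$ we have $\{\lambda_+,r\}\ge\lambda_-(dr)>0$. Put $w=\e^{\phi(r)}w_0$. We take $\phi$ nondecreasing, constant for $r\ll0$ and for $r\ge r_+$, with $\phi'$ large on the compact interval between the end \eqref{eq:end} and $r_2$. Then $\{\lambda_+,w\}>0$ on $\mathcal C$. Uniformity follows from compactness and from the computation in the end.
\end{proof}

\subsection{Uniform Sobolev bounds}
\begin{proposition}\label{prop:sob}
Let $H'=H+L'$, with $L'$ as in \eqref{eq:split}. For each integer $N\ge1$ there are $C_N,\Lambda_N$ such that
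\[
\|\e^{\ii tH'}u\|_N\le C_N\|u\|_N\quad\text{for all }t\ge0,\ \Lambda\ge\Lambda_N.
\]
In particular this holds for $H$ itself.
\end{proposition}
\begin{proof}
Let $\mathcal P=\Op(w^{2N})+C$, with the symbol cut off near $\xi=0$ and $C$ so large that $\br{u,\mathcal Pu}\asymp\|u\|_N^2$. In a local frame, $\ii[H,\mathcal P]\in\Psi^{2N}$ has the principal symbol
\[
\{\sigma,w^{2N}\}+\ii[\sigma,p'],
\]
where $p'$ is the subleading symbol of $\mathcal P$. We have $\pi_\pm[\sigma,p']\pi_\pm=0$ and $\pi_\pm(d\sigma)\pi_\pm=(d\lambda_\pm)\pi_\pm$. So the compression of this symbol to $\Ran\pi_\pm$ is $\{\lambda_\pm,w^{2N}\}$. By Lemma \ref{lem:escape} it is at least $c|\xi|^{2N}$ where $|\lambda_\pm|\le\epsilon|\xi|$.

We may assume $\epsilon<1$. Then at most one of $\lambda_\pm$ is that small, because $\lambda_+-\lambda_-=2|\xi|$. Adding $C\sigma^{2N}$ with $C$ large therefore gives a matrix bounded below by $c|\xi|^{2N}$ everywhere. G\aa rding's inequality yields
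\[
\ii[H,\mathcal P]+CH^{2N}\ge c\,\mathcal P-C.
\]
Both $[L',\mathcal P]$ and $H'^{2N}-H^{2N}$ lie in $\Lambda^{-1/2}\Psi^{2N}$; for the commutator we use that $\mathcal P$ has scalar principal symbol. So for large $\Lambda$ the same inequality holds for $H'$, with $c/2$ in place of $c$.

For $u(t)=\e^{\ii tH'}u$ and $u\in\cH^\infty$ we obtain
\[
\frac d{dt}\br{u(t),\mathcal Pu(t)}\le-\frac c2\br{u(t),\mathcal Pu(t)}+C\|H'^Nu(t)\|^2+C\|u(t)\|^2.
\]
The last two terms are constant in $t$ and bounded by $C\|u\|_N^2$. The claim follows.
\end{proof}

The next statement says that large momenta do not return. It uses nothing about $G$ at the scale $\Lambda$ except its polynomial bounds.

\begin{proposition}\label{prop:noreturn}
For integers $N\ge1+p_+$, for $\Lambda\ge\Lambda_N$ and $s\ge0$,
\[
\|\e^{-\ii sH_\Lambda}u\|_{-N}\le C_N\|u\|_{-N}+C_N\,s\,\Lambda^{-(N-1-p_+)/2}\|u\|.
\]
\end{proposition}
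\begin{proof}
By Duhamel's formula, \eqref{eq:split} and Proposition \ref{prop:sob},
\[
\|(\e^{\ii sH_\Lambda}-\e^{\ii sH'})f\|\le\int_0^s\|L''\e^{\ii s'H'}f\|\,ds'\le Cs\,\Lambda^{-(N-1-p_+)/2}\|f\|_N.
\]
Now write
\[
\br{f,\e^{-\ii sH_\Lambda}u}=\br{\e^{\ii sH'}f,u}+\br{(\e^{\ii sH_\Lambda}-\e^{\ii sH'})f,u}
\]
and take the supremum over $\|f\|_N\le1$.
\end{proof}

\section{Adiabatic projections}\label{sec:adia}

We introduce the weights
\[
\mu=\br\xi\br{\xi/\Lambda}^p,\qquad\nu=\br\xi^{-1}\br{\xi/\Lambda}^{\max(-p,0)}\asymp\br\xi^{-1}+\mu^{-1}.
\]
For $|\xi|\ge1$ the gap $2G_\Lambda|\xi|$ in \eqref{eq:disp} is comparable to $\mu$. Since $p\ge-1$, we have $\mu\ge1$ and $\nu\lesssim\br\xi^{-1}+\Lambda^{-1}$.

\begin{lemma}\label{lem:adia}
For every $j\ge1$ there is a self-adjoint $\Pi_{(j)}\in\Pi_++\Psi(\nu)$ with
\[
\Pi_{(j)}^2-\Pi_{(j)}\in\Psi(\nu^j),\qquad[H_\Lambda,\Pi_{(j)}]\in\Psi(\mu\nu^j).
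\]
\end{lemma}
\begin{proof}
We have $H_\Lambda=(H-\Op(k))+\Op(G_\Lambda k)$. The first term is in $\Psi^1$ and has scalar principal symbol, and the second is in $\Psi(\mu)$. Since $\mu\nu\gtrsim1$, for $y\in S(\mathsf m)$ we get
\begin{equation}\label{eq:comm}
[H_\Lambda,\Op(y)]-\Op([G_\Lambda k,y])\in\Psi(\mu\nu\,\mathsf m).
\end{equation}
Thus $\Pi_{(1)}=\Pi_+$ has the required properties.

Suppose that $\Pi=\Pi_{(j)}$ is given. Set $Z=\Pi^2-\Pi$ and
\[
\Pi'=3\Pi^2-2\Pi^3=\Pi-(2\Pi-1)Z.
\]
Then $\Pi'^2-\Pi'=Z^2(4Z-3)\in\Psi(\nu^{j+1})$. By the Leibniz rule, $R=[H_\Lambda,\Pi']\in\Psi(\mu\nu^j)$. Moreover,
\[
R\Pi'+\Pi'R-R=[H_\Lambda,\Pi'^2-\Pi']\in\Psi(\mu\nu^{j+1}).
\]
Hence the anti-Hermitian symbol $\varrho$ of $R$ satisfies $\pi_\pm\varrho\,\pi_\pm\in S(\mu\nu^{j+1})$ for $|\xi|\ge1$. Put
\[
y=-\frac{\pi_+\varrho\,\pi_--\pi_-\varrho\,\pi_+}{2G_\Lambda|\xi|}\in S(\nu^j),
\]
cut off near $\xi=0$, and $\Pi_{(j+1)}=\Pi'+\Op(y)$. The symbol $y$ is Hermitian, and $[G_\Lambda k,y]$ cancels the off-diagonal part of $\varrho$. So \eqref{eq:comm} gives the claim on the commutator. Since $y$ is off-diagonal, $\pi_+y+y\pi_+-y=0$, which gives $\Pi_{(j+1)}^2-\Pi_{(j+1)}\in\Psi(\nu^{j+1})$.
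\end{proof}

If $p\ge0$ then $\mu\nu^j\le\br\xi^{1+p-j}$, and if $p<0$ then $\mu\nu^j=\nu^{j-1}$. Given $N$, we may therefore take $j$ large and obtain an operator $\Pi_\Lambda=\Pi_{(j)}$ with
\begin{equation}\label{eq:adia}
\begin{aligned}
\|(\Pi_\Lambda-\Pi_+)u\|&\le C\|u\|_{-1}+C\Lambda^{-1}\|u\|,\\
\|[H_\Lambda,\Pi_\Lambda]u\|&\le C\|u\|_{-N}+C\Lambda^{-N}\|u\|.
\end{aligned}
\end{equation}

\section{Propagation in the asymptotically flat end}\label{sec:far}

A \emph{channel} consists of a sign $\pm$, a unit vector $\ee$ and a function $\zeta\in C_c^\infty(\R^3\setminus0;[0,1])$, such that $\ee\cdot\vv_\pm$ is either positive on $\supp\zeta$ or negative on $\supp\zeta$. We call the channel \emph{outgoing} in the first case and \emph{incoming} in the second; these words refer to the backward evolution. Let $3c=\min_{\supp\zeta}|\ee\cdot\vv_\pm|$. For large $R$ we define the contraction
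\[
B_R=\chi(\ee\cdot z/R)\,\zeta(D)\pi^0_\pm(D)\,\chi_{R/4}.
\]

\begin{lemma}\label{lem:far}
For an outgoing channel there is $\epsilon(R,\Lambda)$, tending to $0$ as $R,\Lambda\to\infty$, such that
\[
\|B_{R+cs}\,\e^{-\ii sH_\Lambda}u\|\ge\|B_Ru\|-\epsilon(R,\Lambda)\|u\|\quad\text{for all }s\ge0,\ u\in L^2.
\]
For an incoming channel the same holds with $\e^{\ii sH}$ in place of $\e^{-\ii sH_\Lambda}$.
\end{lemma}
\begin{proof}
For large $|z|$, the operator $H_\Lambda$ is the Weyl quantization of a Hermitian symbol $\sigma_\Lambda$, bounded in $S(\br\xi^{1+p_+})$. Its $z$-derivatives of order $j\ge1$ gain a factor $|z|^{-\delta-j}$. On compact sets in $\xi$, it differs from $\alpha\cdot\xi+m\alpha_0$ by $O(|z|^{-\delta}+\Lambda^{-1})$, together with its $\xi$-derivatives.

Therefore, for $\xi\in\supp\zeta$ and for $|z|\ge R_1$ and $\Lambda$ large, $\sigma_\Lambda$ has a spectral projection $\pi(z,\xi)$ close to $\pi^0_\pm(\xi)$. Its $z$-derivatives decay in the same way, and
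\[
\pi\,(\ee\cdot\partial_\xi\sigma_\Lambda)\,\pi\ge2c\,\pi.
\]
Let $T=\chi_{R_1}\Op^{\rm w}(\chi_{R_1}\zeta\pi)\chi_{R_1}$ and $b_R=\chi(\ee\cdot z/R)$. The symbols $\sigma_\Lambda$ and $\zeta\pi$ commute, so every term in the expansion of $[H_\Lambda,T]$ contains a $z$-derivative. As $|z|\ge R$ on $\supp b_R$,
\begin{equation}\label{eq:far1}
\|b_R[H_\Lambda,T]\|\le CR^{-1-\delta},\qquad\|b_RT-B_R\|\le C(R^{-\delta}+\Lambda^{-1}).
\end{equation}

Put $R_s=R+cs$ and $b=b_{R_s}$. On $\{|z|\ge R_s/2\}$ all the symbols have bounded derivatives as functions of $z/R_s$. The semiclassical calculus with parameter $1/R_s$ shows that $T^*\big(\partial_sb^2+\ii[H_\Lambda,b^2]\big)T$ equals
\[
R_s^{-1}\Op^{\rm w}\Big((\chi^2)'\Big(\frac{\ee\cdot z}{R_s}\Big)\,\zeta^2\,\pi\Big(\ee\cdot\partial_\xi\sigma_\Lambda-c\,\frac{\ee\cdot z}{R_s}\Big)\pi\Big)+O(R_s^{-2}).
\]
This symbol is nonnegative, because $\ee\cdot z/R_s\le2$ on its support. The sharp G\aa rding inequality and the first bound in \eqref{eq:far1} give
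\[
\frac d{ds}\|bT\e^{-\ii sH_\Lambda}u\|^2\ge-CR_s^{-1-\delta}\|u\|^2.
\]
We integrate in $s$ and use the second bound in \eqref{eq:far1}. For an incoming channel, apply the same argument to $-H$.
\end{proof}

\section{Scattering theory and the Unruh state}\label{sec:scatt}

This section concerns the relativistic equation. We set $\Hh=H+\Omega J-q\Phi$.

\subsection{Kruskal coordinates}
Let $r_*$ be the usual primitive of $(r^2+a^2)/\Delta$, and put
\[
V=\e^{\kappa v},\qquad UV=\operatorname{sgn}(r-r_+)\,\e^{2\kappa r_*},\qquad y=(\theta,\varphi-\Omega v).
\]
In these coordinates the metric extends smoothly across the long horizon $\{V=0\}$ \cite{Ca}, and so does the potential $A-\Phi\,dv$. The exterior is $\{U>0,V>0\}$. The flow of $\partial_v+\Omega\partial_\varphi$ is the boost $(U,V,y)\mapsto(\e^{-\kappa\tau}U,\e^{\kappa\tau}V,y)$.

Near $\{V=0\}$ we use the gauge $A-\Phi\,dv$, which amounts to multiplying spinors by $\e^{-\ii q\Phi v}$. We trivialize the spinor bundle by parallel transport along the rays in the $(U,V)$-plane that start at the origin. On the fibers over the crossing sphere the boost acts with two weights, so a spinor splits as $\eta=(\eta^+,\eta^-)$, and its components in a boost-invariant frame are $(V^{-1/2}\eta^+,V^{1/2}\eta^-)$.

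On the slice $\{t=-s\}$ we have $V=\e^{\kappa(h(r)-s)}$ and $U=\e^{\kappa s}x$, where $x=UV\e^{-\kappa h(r)}$ is a defining function of $\{r=r_+\}$. The invariant frame identifies the $+$ components with a subbundle $E_0$ of $E|_{r=r_+}$. Let $\mathfrak k=L^2(\R_U\times\mathbb S^2;E_0)$, with the induced norm, and define $j_s:\mathfrak k\to L^2$ by
\[
(j_s\ff)(x,y)=\chi_0(x)\,\e^{\kappa s/2}\,\ff(\e^{\kappa s}x,y).
\]
Here $\chi_0$ is a cutoff equal to $1$ near $0$, and $E$ is trivialized in the $x$-direction in an axisymmetric way. The maps $j_s$ are uniformly bounded, and $\|j_s\ff\|\to\|\ff\|$.

Let $\eta$ be a smooth, compactly supported spinor near $\{V=0\}$, and let $\eta_s\in L^2$ be its restriction to $\{t=-s\}$, in the original gauge. It is supported in $|x|\le C\e^{-\kappa s}$. The $-$ component contributes $O(\e^{-\kappa s})$ to its norm, so
\begin{equation}\label{eq:profile}
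\eta_s=\e^{\ii s(\Omega J-q\Phi)}j_s\ff+o(1)\quad\text{in }L^2,\qquad\ff=\eta^+|_{V=0}.
\end{equation}

We also need a family of space-like hypersurfaces that cross $\{V=0\}$. By \eqref{eq:metric}, $g^{-1}(dV,dV)=O(V^2)$ and $g^{-1}(dU,dV)>0$ near $\{V=0\}$. Given $c_1$, for $C_1$ large the function $C_1V-U$ has time-like gradient on $\{|U|\le c_1+1\}$ for small $V$, and it increases towards the future. For $|c|\le c_1$ and $s_1$ large, the hypersurfaces
\[
\Sigma_c=\{C_1V-U=c,\ |U|\le c_1+1,\ V>0,\ t\le-s_1\}
\]
are thus uniformly space-like.

\subsection{The wave operator at the horizon}
\begin{lemma}\label{lem:W}
\leavevmode
\begin{enumerate}
\item The strong limit $W=\lim_{s\to\infty}\e^{\ii s\Hh}j_s:\mathfrak k\to L^2$ exists and is an isometry. It commutes with rotations, and
\begin{equation}\label{eq:inter}
\e^{\ii\tau\Hh}W=W\e^{-\ii\kappa\tau\mathfrak a},\qquad\mathfrak a=\ii^{-1}(U\partial_U+\tfrac12).
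\end{equation}
\item If $u\perp\Ran W$, the solution $\psi(t)=\e^{\ii tH}u$, extended by zero to $\{V\le0\}$, is a locally square-integrable weak solution across $\{V=0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u\in L^2$ and $\psi(t)=\e^{\ii tH}u$. Apply the conservation of the current to the part of $\{-s\le t\le-s_1\}$ on the outer side of $\Sigma_c$. Its past boundary lies in $\{t=-s\}$, so the flux of $\psi$ through $\Sigma_c$ is at most $\|u\|^2$. Integrating in $c$, we find that in the Kruskal trivialization
\begin{equation}\label{eq:loc}
\|\psi\|_{L^2(\mathcal K\cap\{V>0\})}\le C_{\mathcal K}\|u\|
\end{equation}
for every compact set $\mathcal K$ near $\{V=0\}$.

Let $\eta$ be as in \eqref{eq:profile} and $s<s'$. By Green's formula, $\br{\eta_s,\psi(-s)}-\br{\eta_{s'},\psi(-s')}$ is the integral over $\{-s'<t<-s\}$ of the pairing of $\psi$ with the Dirac operator applied to $\eta$. This region meets $\supp\eta$ in a set of volume $O(\e^{-\kappa s})$. By \eqref{eq:loc} the integral is $O(\e^{-\kappa s/2})\|u\|$. Since $\br{\eta_s,\psi(-s)}=\br{\e^{\ii sH}\eta_s,u}$, the vectors $\e^{\ii sH}\eta_s$ converge in norm.

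Every $\ff\in C_c^\infty$ arises from some $\eta$. By \eqref{eq:profile} and density, $W$ exists and is isometric. Replacing $s$ by $s+\tau$ in its definition gives \eqref{eq:inter}.

The same Green's formula shows that $\br{W\ff,u}$ is, up to a constant, the integral of that pairing over all of $\{V>0\}$. If $u\perp\Ran W$, this integral vanishes for every $\eta$, which is (2).
\end{proof}

It follows that $\Ran W$ reduces $H$ and $J$. Also,
\begin{equation}\label{eq:Wasym}
\e^{-\ii sH}W\ff-\ff_s\to0,\qquad\ff_s:=\e^{\ii s(\Omega J-q\Phi)}j_s\ff.
\end{equation}

\begin{lemma}\label{lem:polar}
Suppose that the Fourier transform of $\ff$ in $U$ is smooth and compactly supported in $\{\mp\xi>0\}$. Then $\|\ff_s\|_{-N}\le C_N\e^{-N\kappa s}$ for all $N$, and $\Pi_\mp\ff_s\to0$ as $s\to\infty$.
\end{lemma}
\begin{proof}
We can write $\ff=\partial_U^N\ff_N$ with $\ff_N$ of Schwartz class. This gives the first claim.

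Let $\mathfrak m$ be a matrix-valued microlocal defect measure \cite{Ge} of a sequence $\ff_s$, $s\to\infty$. We have $x\ff_s\to0$, the angular derivatives of $\ff_s$ are bounded, and the frequencies in $x$ have the sign $\mp$ and tend to infinity. So $\mathfrak m$ is carried by the directions $\mp dr$ over $\{r=r_+\}$. At these points $\lambda_\pm=0$ by \eqref{eq:speed}, and $\lambda_\mp\ne0$.

By \eqref{eq:inter}, $W\ff$ is in the domain of $H$. Thus $H\e^{-\ii sH}W\ff$ is bounded in $L^2$, and \eqref{eq:Wasym} gives $\sigma\mathfrak m=0$. Hence $\pi_\mp\mathfrak m=0$, which means that $\Pi_\mp\ff_s\to0$.
\end{proof}

\subsection{Completeness}
\begin{proposition}\label{prop:escape}
If $u\perp\Ran W$, there are $s_j\to\infty$ such that $\|\one_{\{r\le R\}}\e^{-\ii s_jH}u\|\to0$ for every $R$.
\end{proposition}
\begin{proof}
We pass to slices that cross the \emph{past} horizon. Let $t^\flat=v-2r_*+h^\flat(r)$. We take $h^{\flat\prime}=h'$ for $r\le r_++\epsilon$ and $h^{\flat\prime}=2r_*'-h'$ for $r\ge r_++2\epsilon$, with a convex combination in between. For $r>r_+$, condition \eqref{eq:h} is convex in $h'$ and invariant under $h'\mapsto2r_*'-h'$. So $h^\flat$ satisfies \eqref{eq:h}. For small $\epsilon$ and a suitable additive constant, $t^\flat\ge t$ in the exterior, with equality for $r\ge r_++2\epsilon$.

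The region $\{U>0\}$, with reversed time orientation and time function $-t^\flat$, is again a Kerr--Newman spacetime as in Section \ref{sec:geo}, in a stationary gauge that is regular across its horizon. We complete its interior as in Subsect.~\ref{ss:slices}. Lemma \ref{lem:interior} and Proposition \ref{prop:sob} then apply to it. Thus the evolution towards decreasing $t^\flat$ is a unitary group without eigenvalues, and it is uniformly bounded on $\cH^1$ in that direction of time. By Rellich's theorem and density, each of its orbits in that direction is precompact in $L^2_{\rm loc}$.

Let $\psi(t)=\e^{\ii tH}u$. By Lemma \ref{lem:W}(2), its restriction to the exterior, extended by zero behind the past horizon, is a solution $\psi^\flat$ of this evolution. By Wiener's theorem there are $s_j\to\infty$ with $\psi^\flat(-s_j)\to0$ weakly, hence in $L^2_{\rm loc}$. Since $t^\flat=t$ for large $r$, we get for every large $R$
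\begin{equation}\label{eq:mass}
\|\one_{\{r>R\}}\psi(-s_j)\|=\|\one_{\{r>R\}}\psi^\flat(-s_j)\|\to\|\psi^\flat\|.
\end{equation}

It remains to show that $\|\psi^\flat\|\ge\|u\|$. Fix $c>0$ and let $s$ be large. Consider the region on the outer side of $\Sigma_c$ that lies below $\{t=-s\}$ and above $\{t^\flat=-s\}\cup\{V=0\}$. No flux enters through $\{V=0\}$, by Lemma \ref{lem:W}(2), and the flux leaving through $\Sigma_c$ is nonnegative. So $\|\psi^\flat\|$ is at least the norm of $\psi(-s)$ on the outer side of $\Sigma_c$. Letting $s\to\infty$ and then $c\to\infty$, we conclude by \eqref{eq:tight}.
\end{proof}

\begin{proposition}\label{prop:enss}
Let $u\perp\Ran W$ have spectral support for $H$ in a compact interval $I$ that does not contain $\pm m$.
\begin{enumerate}
\item If $I\subset(-m,m)$, then $u=0$.
\item If $I\subset\pm(m,\infty)$, there are finitely many outgoing channels of sign $\pm$, with operators $B^i_R$, and bounded sequences $u_{j,i}$ such that, as $j\to\infty$,
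\[
\e^{-\ii s_jH}u-\sum_iu_{j,i}\to0,\qquad B^i_Ru_{j,i}-u_{j,i}\to0\ \text{ for each large }R.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Write $I=[E-\epsilon,E+\epsilon]$ and $u_j=\chi_{R_1}\e^{-\ii s_jH}u$, with $R_1$ large. By Proposition \ref{prop:escape}, $u_j-\e^{-\ii s_jH}u\to0$, and $u_j\to0$ in $L^2_{\rm loc}(\R^3)$.

The operator $H$ is elliptic for large $r$. So $u_j$ is bounded in every Sobolev space, and it tends to zero locally in each of them. Since the coefficients of $H-H_0$ decay,
\[
\limsup_j\|(H_0-E)^nu_j\|\le\epsilon^n\|u\|\quad\text{for all }n.
\]
Hence $\one_{\R\setminus I'}(H_0)u_j\to0$ for any interval $I'$ with $I$ in its interior. This proves (1).

In case (2), take $I'$ compact in $\pm(m,\infty)$. The set $\mathcal K=\{\xi:\pm(\xi^2+m^2)^{1/2}\in I'\}$ is compact and does not contain $0$. For each $(\hat z,\xi)\in\mathbb S^2\times\mathcal K$ there is a unit vector $\ee$ with $\ee\cdot\hat z>0$ and $\ee\cdot\vv_\pm(\xi)\ne0$. By compactness we find finitely many channels $(\pm,\ee_i,\zeta_i)$ and smooth functions $a_i,b_i$ with values in $[0,1]$ such that
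\[
\sum_ia_i(\hat z)b_i(\xi)=1\text{ on }\mathbb S^2\times\mathcal K,\qquad\ee_i\cdot\hat z>0\text{ on }\supp a_i,\qquad\zeta_i=1\text{ on }\supp b_i.
\]
Put $u_{j,i}=\chi_{R_1}a_i(z/|z|)\,b_i(D)\pi^0_\pm(D)u_j$. Then $\sum_iu_{j,i}-u_j\to0$.

On bounded sequences that tend to zero locally, $\chi_{R_1}a_i$ commutes up to $o(1)$ with the Fourier multipliers above, because the commutators gain a factor $\br z^{-1}$. Also, $a_i\,(1-\chi(\ee_i\cdot z/R))$ has bounded support. Therefore
\[
B^i_Ru_{j,i}-u_{j,i}\to0,\qquad\|u_{j,i}\|\le\|B^i_R\,\e^{-\ii s_jH}u\|+o(1).
\]
If the channel $i$ is incoming, Lemma \ref{lem:far} bounds $\|B^i_R\e^{-\ii s_jH}u\|$ by $\|B^i_{R+cs_j}u\|+\epsilon(R)\|u\|$. Letting $j\to\infty$ and then $R\to\infty$ gives $u_{j,i}\to0$. So the incoming channels can be dropped.
\end{proof}

\subsection{The Unruh state}
\begin{definition}
The \emph{Unruh state} $\omega_{\rm U}$ is the gauge-invariant quasi-free state with covariances
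\[
C^\pm=W\one_{\R^\pm}(-\ii^{-1}\partial_U)W^*+\one_{\R^\pm}(H)(1-WW^*).
\]
\end{definition}

By Lemmas \ref{lem:interior} and \ref{lem:W}, the $C^\pm$ are complementary projections that commute with $H$ and $J$. So $\omega_{\rm U}$ is a pure, stationary and axisymmetric state.

To obtain \eqref{eq:thermal}, let $u$ be supported in $\{r>r_+\}$. Then $\e^{-\ii sH}u$ is supported in $\{r\ge r_+\}$ for $s\ge0$, so $W^*u$ is supported in $\{U\ge0\}$. By \cite[Lem.~D.1]{GHW}, the compression of $\one_{\R^\pm}(\ii^{-1}\partial_U)$ to $L^2(\R^+)$ equals $(1+\e^{\mp2\pi\mathfrak a})^{-1}$. Together with \eqref{eq:inter}, this shows that $C^-$ and \eqref{eq:thermal} have the same matrix elements between exterior data.

\begin{remark}
By causality, the restriction of $\omega_{\rm U}$ to $\{r>r_1\}$ does not depend on the completion of the interior. The proof of Lemma \ref{lem:W} identifies $W^*$ with the trace on the long horizon. For $m=Q=0$ and one chirality, the restriction is thus the state of \cite{GHW}.
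\end{remark}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}
All limits below are taken along an arbitrary sequence $(t,\Lambda)$ satisfying \eqref{eq:regime}.

\emph{Step 1: reduction.} We will show that
\begin{equation}\label{eq:goal}
\big\|(c_\Lambda^\mp)^{1/2}\e^{-\ii tH_\Lambda}f\big\|\to0\quad\text{for }f\in\Ran C^\pm,
\end{equation}
with $f\in\Ran W$ in case (1). This implies the theorem, for the following reason.

The annihilation operators of the Fock state $\omega_{\rm U}$ are $\psi(f)$ for $f\in\Ran C^+$ and $\psi^*(f)$ for $f\in\Ran C^-$. By \eqref{eq:goal}, each such operator $\mathsf a$ satisfies $\omega_\Lambda\circ\tau_t^\Lambda(\mathsf a^*\mathsf a)\to0$. Any polynomial $\cO$ in the fields is $\omega_{\rm U}(\cO)$ plus a sum of monomials which end with some $\mathsf a$ or begin with some $\mathsf a^*$. The expectations of these monomials tend to zero by the Cauchy--Schwarz inequality, and polynomials are dense.

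The operators in \eqref{eq:goal} are contractions, so it suffices to treat a total set of vectors $f$.

\emph{Step 2: the horizon part.} Let $f=W\ff$ with $\ff$ as in Lemma \ref{lem:polar}. Such vectors are dense in $\Ran W\cap\Ran C^\pm$. Put $S=\min(t,c_0\log\Lambda)$, so that $S\to\infty$. By Lemma \ref{lem:short} and \eqref{eq:Wasym}, $\e^{-\ii SH_\Lambda}f-\ff_S\to0$. Set $u(s)=\e^{-\ii sH_\Lambda}\ff_S$, so that
\[
\e^{-\ii tH_\Lambda}f-u(t-S)\to0.
\]
We claim that
\begin{equation}\label{eq:claim}
\|u(t-S)\|_{-1}\to0,\qquad\Pi_\mp u(t-S)\to0.
\end{equation}
Along the terms of the sequence with $t=S$, this is Lemma \ref{lem:polar}. For the other terms, $\e^{\kappa S}=\Lambda^{c_0\kappa}$. Choose an integer $N$ with
\[
c_0\kappa N\ge d+1,\qquad(N-1-p_+)/2\ge2d+1.
\]
Lemma \ref{lem:polar} and Proposition \ref{prop:noreturn} give
\[
\|u(s)\|_{-N}\le C\Lambda^{-d-1}\quad\text{for }0\le s\le\Lambda^d.
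\]
By interpolation with the $L^2$ bound, this proves the first part of \eqref{eq:claim}.

Let $\Pi_\Lambda$ satisfy \eqref{eq:adia} for this $N$. By Duhamel's formula,
\[
\big\|\Pi_\Lambda u(t-S)-\e^{-\ii(t-S)H_\Lambda}\Pi_\Lambda\ff_S\big\|\le\int_0^{t-S}\|[H_\Lambda,\Pi_\Lambda]u(s)\|\,ds\le C\Lambda^{-1}.
\]
By \eqref{eq:adia}, $\Pi_\Lambda-\Pi_+$ tends to zero on both $\ff_S$ and $u(t-S)$. Since $\Pi_\mp\ff_S\to0$, the second part of \eqref{eq:claim} follows.

By \eqref{eq:claim}, for every fixed $R$,
\[
u(t-S)=\Pi_\pm\one_{[R,\infty)}(\br D)\,u(t-S)+o(1).
\]
Now \eqref{eq:S1} gives \eqref{eq:goal}. This proves part (1) of the theorem.

\emph{Step 3: the far part.} The operator $H$ has no eigenvalues. By Proposition \ref{prop:enss}(1), the vectors $f\perp\Ran W$ with spectral support in a compact subinterval of $\pm(m,\infty)$ are therefore dense in $(\Ran W)^\perp\cap\Ran C^\pm$. Take such an $f$, with the channels and the vectors $u_{j,i}$ of Proposition \ref{prop:enss}(2). Below, $C$ depends only on $f$.

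Let $0<\epsilon<1$. Choose $R$ so large that $\epsilon(R,\Lambda)\le\epsilon$ in Lemma \ref{lem:far}, for all these channels and all large $\Lambda$. Then fix $j$ such that
\[
\Big\|\e^{-\ii s_jH}f-\sum_iu_{j,i}\Big\|\le\epsilon,\qquad\|B^i_Ru_{j,i}\|\ge\|u_{j,i}\|-\epsilon.
\]
By Lemma \ref{lem:short}, for large $\Lambda$ the vector $\e^{-\ii tH_\Lambda}f$ is within $2\epsilon$ of $\sum_iu_i$, where $u_i=\e^{-\ii(t-s_j)H_\Lambda}u_{j,i}$.

Let $B=B^i_{R+c(t-s_j)}$. Lemma \ref{lem:far} gives $\|Bu_i\|\ge\|u_i\|-C\epsilon$. Since $B$ is a contraction,
\[
\|u_i-B^*Bu_i\|^2\le\|u_i\|^2-\|Bu_i\|^2\le C\epsilon.
\]
By \eqref{eq:S2}, $\|(c_\Lambda^\mp)^{1/2}B^*\|\to0$. Hence the upper limit of the norm in \eqref{eq:goal} is at most $C\epsilon^{1/2}$. As $\epsilon$ is arbitrary, this completes the proof. \qed

\begin{remark}
For $G\equiv1$ and a fixed initial state, one may take $\Lambda=t$. The theorem then gives the convergence to $\omega_{\rm U}$ in the relativistic theory, with no restriction on the time.
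\end{remark}

\subsection{Interactions of trans-Planckian quanta}
We first make the adiabatic vacuum an exact projection.

\begin{lemma}\label{lem:P}
For each integer $N\ge1$ there is an orthogonal projection $P$ on $L^2$, bounded on $\cH^{\pm N}$, such that $P-\Pi_+:\cH^{-1}\to L^2$ and $[H,P]:\cH^{-N}\to\cH^N$ are bounded.
\end{lemma}
\begin{proof}
Take $\Pi=\Pi_{(j)}$ from Lemma \ref{lem:adia}, with $G\equiv1$ and $j=2N+1$. Put $Z=\Pi^2-\Pi\in\Psi^{-j}$ and $P=\one_{[1/2,\infty)}(\Pi)$. The function $\one_{[1/2,\infty)}(x)-(3x^2-2x^3)$ equals $(x^2-x)^2\phi(x)$ with $\phi$ locally bounded. Hence
\[
P-\Pi=-(2\Pi-1)Z+Z\phi(\Pi)Z.
\]
The first term is in $\Psi^{-j}$, and the second maps $\cH^{-j}$ to $\cH^j$. Since $[H,\Pi]\in\Psi^{-2N}$, all the claims follow.
\end{proof}

We allow a \emph{reservoir}: a Hilbert space $\mathfrak h$, with a self-adjoint Hamiltonian $H_{\mathfrak h}$ and a projection $P_{\mathfrak h}$ that commutes with it. On $\CAR(L^2\oplus\mathfrak h)$, let $\omega_0$ be the Fock state with $c^+=\tilde P:=P\oplus P_{\mathfrak h}$. Its annihilation operators are
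\[
\mathsf a(u)=\psi(\tilde Pu)+\psi^*((1-\tilde P)u).
\]
Let $\omega_t$ be the evolution of $\omega_0$ under $H\oplus H_{\mathfrak h}$. For $u\in L^2\oplus\mathfrak h$, we write $\|u\|_{-N}$ for the $\cH^{-N}$ norm of the component in $L^2$.

\begin{theorem}\label{thm:int}
There is a constant $C_N$, independent of the reservoir, such that for all $t\ge0$:
\begin{enumerate}
\item $\omega_t(\mathsf a(u)^*\mathsf a(u))\le C_N\,t\,\|u\|_{-N}^2$ for all $u$.
\item Let $\mathcal V(t)$ be a norm continuous family of self-adjoint elements of the algebra, given by norm convergent sums
\[
\mathcal V(t)=\sum_iY_i(t)\,\mathsf a(u_i(t)),\qquad\sum_i\|Y_i(t)\|\,\|u_i(t)\|_{-N}\le\epsilon,
\]
where the $Y_i(t)$ are arbitrary elements of the algebra. Let $\omega_t^{\mathcal V}$ be the evolution of $\omega_0$ under the dynamics perturbed by $\mathcal V$. Then
\[
\|\omega_t^{\mathcal V}-\omega_t\|\le C_N\,\epsilon\,t^{3/2}.
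\]
\end{enumerate}
\end{theorem}
\begin{proof}
The covariance $c^+$ of $\omega_t$ is $(P+d_t)\oplus P_{\mathfrak h}$, where
\[
d_t=\e^{\ii tH}P\e^{-\ii tH}-P=\int_0^t\e^{\ii sH}\,\ii[H,P]\,\e^{-\ii sH}\,ds.
\]
By Proposition \ref{prop:sob} and its dual, $d_t:\cH^{-N}\to\cH^N$ has norm at most $Ct$. If $u'$ is the component of $u$ in $L^2$, gauge invariance gives
\[
\omega_t(\mathsf a(u)^*\mathsf a(u))=\br{(1-P)u',d_t(1-P)u'}-\br{Pu',d_tPu'}.
\]
Since $P$ is bounded on $\cH^{-N}$, this proves (1).

By (1) and the triangle inequality in the GNS space of $\omega_s$, we have $\omega_s(\mathcal V(s)^2)^{1/2}\le C\epsilon s^{1/2}$. Let $\tau^{\mathcal V}_{s,t}$ be the perturbed Heisenberg evolution from time $s$ to time $t$. Duhamel's formula and the Cauchy--Schwarz inequality give
\[
|\omega^{\mathcal V}_t(\cO)-\omega_t(\cO)|\le\int_0^t\big|\omega_s\big([\mathcal V(s),\tau^{\mathcal V}_{s,t}(\cO)]\big)\big|\,ds\le2\|\cO\|\int_0^t\omega_s(\mathcal V(s)^2)^{1/2}\,ds.
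\]
This proves (2).
\end{proof}

If the $L^2$ component of a unit vector $u$ lies in the range of $\one_{[\Lambda,\infty)}(\br D)$, then $\|u\|_{-N}\le\Lambda^{-N}$. Theorem \ref{thm:intro2} follows, the total strength being $\sum_i\|Y_i\|\,\|u_i\|$. The hypothesis in (2) allows trans-Planckian quanta to scatter off each other or off low-energy quanta, and to be absorbed by the reservoir, with no symmetry. It excludes their creation out of the vacuum.

The state with $c^+=P$ satisfies \eqref{eq:S1}. By Theorem \ref{thm:main}(1) with $G\equiv1$, the interacting states $\omega_t^{\mathcal V}$ therefore converge to $\omega_{\rm U}$ on $\CAR(\Ran W)$ whenever $t\to\infty$ and $\epsilon t^{3/2}\to0$.

\end{document}
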